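\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\eps}{\varepsilon}

\title{\bf\Large Cutoff for non-gradient partial exclusion processes\\ in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine to leading order the mixing time of reversible partial exclusion processes on the $d$-dimensional torus of side $N$, with maximal occupancies, one-site energies and local jump rates sampled from a stationary ergodic environment. We assume neither duality, nor attractiveness, nor a gradient condition. For almost every environment, in every dimension and at every non-trivial density, there is cutoff in total variation at time $dN^2\log N/(2\lambda)$. Here $\lambda$ is the spectral gap of the heat equation with the Green--Kubo diffusion matrix. The class contains the generalized exclusion process, exclusion with speed change and the lattice gas with site disorder. The proof rests on a quenched linear response estimate which is uniform over all amplitudes between the fluctuation scale and the hydrodynamic scale. Hypercontractivity allows us to iterate it for logarithmically many units of diffusive time.
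\end{abstract}

\section{Introduction}

A hydrodynamic limit describes a conservative particle system on a torus of side $N$ for times of order $N^2$. In a random environment it also shows that the disorder homogenizes, so that only an effective diffusion matrix is visible on large scales.

One would like to know whether this matrix also determines when the \emph{entire microscopic configuration} reaches equilibrium. The expected answer follows from a short computation. In units of its equilibrium fluctuations, the slowest Fourier mode of the density starts at size $N^{d/2}$. It then decays like $e^{-\lambda t/N^2}$, where $\lambda$ is the gap of the linearized hydrodynamic equation. It is lost in the noise at time $dN^2\log N/(2\lambda)$, and the system should mix abruptly at that time.

A proof needs two things that a hydrodynamic limit does not give. The macroscopic equation must remain accurate while the signal decreases by a power of $N$, and no other observable may keep a longer memory than the density. For self-dual systems, such as the partial exclusion process of Floreani, Redig and Sau \cite{FRS}, the first point reduces to the study of one random walk. This reduction is lost under a generic perturbation of the rates. We settle both points without it.

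\subsection{Model}

Let $\mathcal S$ be a finite set of \emph{types}. Each $b\in\mathcal S$ carries a maximal occupancy $\alpha(b)\geq1$ and a positive log-concave sequence of weights $\gamma_b(0),\dots,\gamma_b(\alpha(b))$. An environment is an element $\omega\in\mathcal S^{\Z^d}$. We set $\alpha_x=\alpha(\omega_x)$ and $\mathfrak c=\max_b\alpha(b)$.

\begin{assumption}[Ergodicity]\label{as:env}
The law $\cP$ of $\omega$ is stationary and ergodic under the translations of $\Z^d$.
\end{assumption}

We discard the types for which $\cP(b):=\cP(\omega_0=b)$ vanishes. A configuration is a collection of occupation variables $\eta(x)\in\{0,\dots,\alpha_x\}$. A jump from $x$ to $y$ is \emph{possible} if $\eta(x)>0$ and $\eta(y)<\alpha_y$, and it leads to $\eta^{x,y}=\eta-\delta_x+\delta_y$. A function of $(\omega,\eta)$ is \emph{local} if it depends on finitely many coordinates, and $\tau_xf(\omega,\eta)=f(\omega_{x+\cdot},\eta(x+\cdot))$. For $\theta\in\R$, let $\nu^\omega_\theta$ be the product measure with marginals
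\[
\nu_\theta^\omega(\eta(x)=n)\propto\gamma_{\omega_x}(n)\,e^{\theta n}.
\]

\begin{assumption}[Jump rates]\label{as:rates}
The nearest-neighbor rates $r_{x,y}=\tau_xr_{0,y-x}$ are non-negative local functions, positive exactly when the jump is possible. They satisfy detailed balance:
\[
\gamma_{\omega_x}(\eta(x))\,\gamma_{\omega_y}(\eta(y))\,r_{x,y}(\omega,\eta)
=\gamma_{\omega_x}(\eta(x)-1)\,\gamma_{\omega_y}(\eta(y)+1)\,r_{y,x}(\omega,\eta^{x,y}).
\]
\end{assumption}

We identify the torus $\T_N^d$ with $\{0,\dots,N-1\}^d$. The environment on it, extended periodically, is denoted by $\omega^N$. The process has $k_N$ particles and generator
\[
L_Nf(\eta)=\sum_{x\in\T_N^d}\ \sum_{y\sim x}r_{x,y}(\omega^N,\eta)\,\big(f(\eta^{x,y})-f(\eta)\big).
\]
It is irreducible and reversible with respect to the canonical measure $\pi$, which is $\nu_\theta^{\omega^N}$ conditioned on having $k_N$ particles. The main examples are the following.
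\begin{itemize}
\item[(a)] The self-dual process of \cite{FRS}: $\gamma_b(n)=\binom{\alpha(b)}{n}$ and $r_{x,y}=\eta(x)(\alpha_y-\eta(y))$.
\item[(b)] Generalized exclusion, in which $\gamma_b\equiv1$ and every possible jump has rate one. For constant $\alpha\geq2$ this is the model of \cite{KLO}.
\item[(c)] Exclusion with speed change \cite{FUY}: $\alpha\equiv1$, $\gamma_b\equiv1$ and $r_{x,y}=c_{x,y}\,\eta(x)(1-\eta(y))$. Here $c_{x,y}=c_{y,x}>0$ is local and does not depend on $\eta(x),\eta(y)$.
\item[(d)] The lattice gas with site disorder \cite{FM,Q06}: $\alpha\equiv1$, the ratio $\gamma_b(1)/\gamma_b(0)$ depends on $b$, and the rates are, e.g., of Metropolis type.
\end{itemize}

\subsection{Quenched cutoff and discussion of related literature}

Our main result, Theorem \ref{th:main}, proves the above prediction under Assumptions \ref{as:env} and \ref{as:rates}. No mixing condition on the environment is needed, and the rates need not be close to those of a solvable model.

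For the simple exclusion process, Wilson \cite{Wil} obtained the sharp lower bound from an explicit eigenfunction. Lacoin \cite{Lac1,Lac2} proved cutoff on the segment and on the circle. Inhomogeneous conductances in dimension one are treated by Yang \cite{Yang} and by Tang and Yang \cite{TY}. Higher dimensions were settled recently. Chen \cite{Chen} finds the cutoff profile on tori of dimension $d\geq2$, and Hermon, Kozma and Salez \cite{HKS} prove cutoff on tori and on much more general graphs. All these works concern stirring dynamics, for which the expected occupation variables solve a closed linear equation. Example (a) is of this kind, and it is not the case for which we claim novelty.

In examples (b)--(d) there is in general no closed equation and no explicit eigenfunction. Their hydrodynamic limits \cite{KLO,FUY,FM,Q06} rely on the non-gradient method of Varadhan \cite{Var} and Quastel \cite{Q92}; see \cite{FGW} for a quantitative version in case (c). Logarithmic Sobolev inequalities such as those of \cite{LuYau,Yau} bound the mixing time by $CN^2\log N$, with an unidentified constant. We know of no earlier proof of cutoff for these non-gradient models, in any dimension, even in the absence of disorder.

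Several ingredients of the proof have precedents. The decomposition of closed forms is Varadhan's idea; we prove it for ergodic environments. Two-scale convergence was used for self-dual exclusion by Faggionato \cite{Fag}. Amplitudes between the fluctuation and hydrodynamic scales are those of moderate deviations, studied for simple exclusion by Gao and Quastel \cite{GQ}. Splitting the entropy into block sums and a remainder follows \cite{GOVW}, and hypercontractivity is used to prove cutoff for Glauber dynamics in \cite{LS}. Lemma \ref{le:move} is a variant of the moving particle lemma of Quastel and Yau (see \cite{Q06}). Our proof of Proposition \ref{pr:lsi} uses a localization scheme in the sense of Chen and Eldan \cite{CE}. The new steps are the uniform linear response estimate of Theorem \ref{th:lr} and its iteration in Proposition \ref{pr:iter}.

Section \ref{se:main} contains the main theorem, the functional inequalities that we need and an outline of the argument. Linear response is established in Section \ref{se:lr}, and cutoff in Section \ref{se:cut}. The functional inequalities are proved in two appendices.

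\section{Main result and strategy of the proof}\label{se:main}

Let $m_b(\theta)$ and $\chi_b(\theta)$ be the mean and the variance of the occupation of a site of type $b$ under $\nu^\omega_\theta$. Given $\rho\in(0,\E_\cP[\alpha_0])$, define $\theta$ and $\chi$ by
\[
\sum_b\cP(b)\,m_b(\theta)=\rho,\qquad \chi=\sum_b\cP(b)\,\chi_b(\theta).
\]
Let $\Q(d\omega,d\eta)=\cP(d\omega)\,\nu_\theta^\omega(d\eta)$. This law is ergodic under translations, being a factor of the product of $\cP$ and an i.i.d.\ field. Write $r_i=r_{0,e_i}$ and $\nabla_{x,i}f=f(\eta^{x,x+e_i})-f(\eta)$.

Let $\cH$ be the Hilbert space of vectors $w=(w_1,\dots,w_d)$, with $w_i$ defined where $r_i>0$, and with norm
\[
\|w\|^2=\sum_i\Q(r_iw_i^2).
\]
It contains the constant vectors $q\in\R^d$. For local $F$, it also contains the vector $\nabla\Gamma_F$ with components $\sum_x\nabla_{0,i}\tau_xF$. Let $\cH_0$ be the closure of the space of all $\nabla\Gamma_F$, and let $\Pi$ be the orthogonal projection onto $\cH_0^\perp$. The symmetric \emph{Green--Kubo matrix} $D=D(\rho)$ and the number $\lambda=\lambda(\rho)$ are given by
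\begin{equation}\label{eq:GK}
q\cdot Dq=\frac1\chi\inf_F\|q+\nabla\Gamma_F\|^2=\frac{\|\Pi q\|^2}{\chi},\qquad
\lambda=4\pi^2\min_{m\in\Z^d\setminus\{0\}}m\cdot Dm.
\end{equation}
Thus $\lambda$ is the spectral gap of $\nabla\cdot D\nabla$ on the unit torus $\T^d$. Finally, set
\[
t^N_{\rm mix}(\eps)=\inf\Big\{t\geq0:\ \max_\eta\big\|e^{tL_N}(\eta,\cdot)-\pi\big\|_{\rm TV}\leq\eps\Big\}.
\]

\begin{theorem}[Cutoff in quenched random environment]\label{th:main}
Let $d\geq1$, and let Assumptions \ref{as:env} and \ref{as:rates} hold. The matrix $D(\rho)$ is positive definite for all $\rho\in(0,\E_\cP[\alpha_0])$. Moreover, for $\cP$-a.e.\ $\omega$, for all such $\rho$, all sequences with $k_N/N^d\to\rho$ and all $\eps\in(0,1)$,
\[
\lim_{N\to\infty}\frac{t^N_{\rm mix}(\eps)}{N^2\log N}=\frac{d}{2\lambda(\rho)}.
\]
\end{theorem}

\begin{remark}[Scope]
For simple exclusion $D$ is the identity, and we recover the time $dN^2\log N/(8\pi^2)$. In general $D$ depends on $\rho$. Only its value at the equilibrium density enters, although the initial configuration is arbitrary. The theorem does not identify the cutoff window. The proof uses that the grand canonical measures are products and that there are finitely many types, so it does not cover Kawasaki dynamics for the Ising model.
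\end{remark}

\subsection{Functional inequalities}

From now on we fix $\rho$ and $(k_N)$. We also fix an environment such that
\begin{equation}\label{eq:erg}
N^{-d}\sum_{x\in\T_N^d}\psi(\tfrac xN)\,\tau_xf(\omega^N)\longrightarrow\E_\cP[f]\int_{\T^d}\psi
\end{equation}
for all local $f=f(\omega)$ and all continuous $\psi$. By the ergodic theorem, almost every $\omega$ has this property. We take $N$ large. Constants may depend on the model, on $\rho$ and on fixed test functions, but not on $N$.

\emph{Time is henceforth sped up by $N^2$.} We write $P_t=e^{tN^2L_N}$ and
\[
I(g)=-N^2\pi(gL_Ng)=N^2\sum_{x,i}\pi\big(\tau_xr_i\,(\nabla_{x,i}g)^2\big),\qquad J(g)=I(g)+\log N.
\]
Let $\nu=\nu^{\omega^N}_{\theta_N}$, where $\theta_N$ is chosen so that the mean number of particles is $k_N$. Then $\theta_N\to\theta$. The fluctuation field is
\[
Y(\phi)=N^{-d/2}\sum_x\phi(\tfrac xN)\,\big(\eta(x)-\nu(\eta(x))\big).
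\]
Note that $Y(1)=0$ on the support of $\pi$.

Fix $\kappa>0$ such that $m_b(\theta)/\alpha(b)\in(2\kappa,1-2\kappa)$ for all $b$. A number $n$ of particles in a finite set $Q$ is \emph{regular} if $n/\sum_{x\in Q}\alpha_x\in[\kappa,1-\kappa]$. In particular, $k_N$ is regular in $\T_N^d$.

Let $\mu$ be a grand canonical or canonical measure on $Q$, in an arbitrary environment. For $x\neq y$, put
\[
\Delta_g(x,y)=\big\|g-\mu\big(g\mid\eta(x)+\eta(y),\ (\eta(z))_{z\neq x,y}\big)\big\|_{L^2(\mu)}.
\]
As there are finitely many types, this is comparable to the norm of $g(\eta^{x,y})-g(\eta)$ on the set where the jump is possible. If $x$ and $y$ have the same type, the exchange $S_{x,y}$ of their occupation variables preserves $\mu$, and $\|g\circ S_{x,y}-g\|_{L^2(\mu)}\leq2\Delta_g(x,y)$.

The next two results are proved in Appendix \ref{ap:lsi}. Their constants do not depend on the environment.

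\begin{lemma}[Moving particles]\label{le:move}
There is $C<\infty$ such that, for all $n$ and all distinct sites $x_0,\dots,x_n$,
\[
\Delta_g(x_0,x_n)\leq C\sum_{j=1}^n\Delta_g(x_{j-1},x_j).
\]
\end{lemma}

\begin{proposition}[Logarithmic Sobolev inequality]\label{pr:lsi}
Let $Q$ be a box with sides in $[\ell,2\ell]$, and let $\mu$ be a canonical measure on $Q$ with a regular number of particles. Then
\[
\Ent_\mu(g^2)\leq C\ell^2\sum_{x,y\in Q:\,x\sim y}\Delta_g(x,y)^2.
\]
\end{proposition}

In particular, $\Ent_\pi(g^2)\leq CI(g)$, and the corresponding Poincar\'e inequalities hold. The remaining statements are proved in Appendix \ref{ap:aux}.

\begin{lemma}[Concentration]\label{le:conc}
Consider independent log-concave occupation variables on $Q$ whose sum has an integer mean $n$. Then the sum equals $n$ with probability at least $(1+\mathfrak c|Q|)^{-2}$. Consequently, $\pi\leq N^C\nu$.

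Moreover, let $f$ be local and $V=\sum_xa_x(\tau_xf-\nu(\tau_xf))$. Then $\nu(e^V)\leq\exp(C_f\sum_xa_x^2)$ and, whenever $\pi(g^2)=1$,
\begin{equation}\label{eq:conc}
|\pi(g^2V)|\leq C_f\Big(J(g)\sum_xa_x^2\Big)^{1/2}.
\end{equation}
\end{lemma}

Let $\mathbf Y=\mathbf Y^M$ be the vector with entries $Y(\sqrt2\cos(2\pi m\cdot))$ and $Y(\sqrt2\sin(2\pi m\cdot))$, for $0<|m|\leq M$, with one $m$ from each pair $\pm m$. Let $\mathsf A$ be the diagonal matrix with the corresponding entries $\lambda_m=4\pi^2m\cdot Dm$.

\begin{proposition}[Finitely many modes control the entropy]\label{pr:def}
For every $\eps>0$ there are $M$ and $C$ such that, for all large $N$ and all $g$,
\[
\Ent_\pi(g^2)\leq\eps I(g)+C\,\pi\big(g^2(|\mathbf Y^M|^2+\log N)\big).
\]
\end{proposition}

\begin{lemma}[Hypercontractivity]\label{le:hyp}
Assume that $\Ent_\pi(g^2)\leq\eps I(g)+B\pi(g^2)$, with $B\geq0$, for all $g$ supported in a set $E$. Let $P^E_t$ be the semigroup killed outside $E$. If $f\geq0$, $\pi(f)\leq1$ and $\|f\|_{L^2(\pi)}\leq e^h$ with $h\geq0$, then
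\[
\|P^E_tf\|_{L^2(\pi)}\leq\exp\big(B+2e^{-4t/\eps}h\big).
\]
\end{lemma}

\subsection{Strategy of the proof}

Suppose that the modes $\mathbf Y$ have size $a$, with $\log N\leq a\leq\delta N^{d/2}$, and that the law of the system has a density of $L^2(\pi)$-norm at most $e^{Ka^2}$. We prove two facts about the next unit of time.
\begin{itemize}
\item[(i)] With overwhelming probability, $\mathbf Y$ follows the linear flow $e^{-t\mathsf A}$ up to an error $\eps a$. This comes from a homogenization result, Theorem \ref{th:lr}.
\item[(ii)] On this event, the bound on the density is restored, with the same $K$ and with the \emph{new} amplitude in place of $a$. This comes from Proposition \ref{pr:def} and Lemma \ref{le:hyp}.
\end{itemize}
The error in (i) is relative to the current amplitude. Over $n$ steps it therefore changes the amplitude only by a factor $e^{O(\eps n)}$. For this reason no rate of homogenization is needed, and ergodicity suffices.

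The logarithmic Sobolev inequality, whose constant is not sharp, handles the two ends of the evolution. It leads from an arbitrary configuration to amplitude $\delta N^{d/2}$ in time $O(1)$, and from amplitude $\log N$ to equilibrium in time $O(\log\log N)$.

\section{Quenched linear response at all scales}\label{se:lr}

The goal of this section is the following static estimate.

\begin{theorem}[Linear response]\label{th:lr}
Let $\phi\in C^\infty(\T^d)$ and $\eps>0$. There are local functions $F_1,\dots,F_d$ and a constant $C$ with the following property. Set
\begin{align*}
Z_N&=N^{-d/2-1}\sum_{x,j}\partial_j\phi(\tfrac xN)\,\big(\tau_xF_j-\nu(\tau_xF_j)\big),\\
R_N&=N^2L_N\big(Y(\phi)+Z_N\big)-Y(\nabla\cdot D\nabla\phi).
\end{align*}
Then, for all large $N$ and all $g$ with $\pi(g^2)=1$,
\begin{equation}\label{eq:lr}
|\pi(g^2R_N)|\leq\eps\sqrt{J(g)}+CN^{-d/2}J(g).
\end{equation}
\end{theorem}

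The proof is by compactness. Section \ref{se:closed} describes the possible limits of the microscopic gradient of $g^2$, and Section \ref{se:two} relates them to the density profile. Throughout, $\Lambda_\ell=\{1,\dots,\ell\}^d$.

\subsection{Closed forms}\label{se:closed}

An element $w\in\cH$ assigns the value $\tau_xw_i(\omega,\eta)$ to the jump from $\eta$ to $\eta^{x,x+e_i}$, and the opposite value to the reverse jump. We call $w$ \emph{closed} if, $\Q$-a.s., these values add up to zero along every finite cycle of jumps. In that case the sum $w(\eta\to\eta')$ along a finite sequence of jumps from $\eta$ to $\eta'$ does not depend on the sequence. Every element of $\R^d+\cH_0$ is closed.

\begin{proposition}\label{pr:closed}
Every closed $w\in\cH$ belongs to $\R^d+\cH_0$.
\end{proposition}

\begin{proof}
Assume $\|w\|\leq1$. Let $\cF_Q$ be generated by $\omega$ and by $(\eta(x))_{x\in Q}$, and let $\|\cdot\|_2$ be the norm of $L^2(\Q)$. Define $\partial_y^+f=f(\eta+\delta_y)-f(\eta)$ on the event $H_y=\{\eta(y)<\alpha_y\}$, and $\partial^+_yf=0$ elsewhere.

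\emph{Step 1: a primitive.} Let $G$ be the event that the number of particles in $\Lambda_{3\ell}$ is regular. Then $\Q(G)\to1$ as $\ell\to\infty$. Since $\nu^\omega_\theta$ is a product measure, conditioning on $\cF_{\Lambda_{3\ell}}$ preserves closedness for jumps inside $\Lambda_{3\ell}$. Hence there is an $\cF_{\Lambda_{3\ell}}$-measurable $\Psi$, with mean zero given $\omega$ and the number of particles in $\Lambda_{3\ell}$, such that
\[
\nabla_{x,i}\Psi=\ind_G\,\Q(\tau_xw_i\mid\cF_{\Lambda_{3\ell}})
\]
for all possible jumps in the box. The Poincar\'e inequality gives $\|\Psi\|_2\leq C\ell^{1+d/2}$. Lemma \ref{le:move}, applied along a shortest path, gives
\begin{equation}\label{eq:yy}
\big\|\ind_{H_y\cap H_{y'}}(\partial_y^+\Psi-\partial_{y'}^+\Psi)\big\|_2\leq C|y-y'|,\qquad y,y'\in\Lambda_{3\ell}.
\end{equation}
For $y,y'\in\Lambda_{2\ell}$, the same bound holds for $\bar\Psi=\Q(\Psi\mid\cF_{\Lambda_{2\ell}})$. We claim that
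\begin{equation}\label{eq:add}
\|\partial_y^+\bar\Psi\|_2\leq C\ell,\qquad y\in\Lambda_{2\ell}.
\end{equation}
Let $\operatorname{av}$ denote the average over $y'\in\Lambda_{3\ell}\setminus\Lambda_{2\ell}$. Put $U=\operatorname{av}\ind_{H_{y'}}$ and $\bar U=\nu_\theta^\omega(U)\geq c$. On $H_y$,
\[
\bar U\,\partial_y^+\bar\Psi=\Q\Big((\bar U-U)\,\partial_y^+\Psi+\operatorname{av}\ind_{H_{y'}}(\partial_y^+\Psi-\partial_{y'}^+\Psi)+\operatorname{av}\partial_{y'}^+\Psi\ \Big|\ \cF_{\Lambda_{2\ell}}\Big).
\]
The middle term has norm $O(\ell)$ by \eqref{eq:yy}. In the last term, a change of variables replaces $\partial^+_{y'}\Psi$ by $\Psi s_{y'}$, where $s_{y'}$ is a bounded function of $(\omega_{y'},\eta(y'))$ that is centered given $\omega$. Both $\bar U-U$ and $\operatorname{av}s_{y'}$ have conditional variance $O(\ell^{-d})$. By the conditional Cauchy--Schwarz inequality, the first and last terms have norm at most $C\ell^{-d/2}\|\Psi\|_2\leq C\ell$. This proves \eqref{eq:add}.

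\emph{Step 2: the cost of adding a particle is asymptotically constant.} Fix a face of $\Lambda_\ell$. Let $y=z+y_0$, where $z$ is uniform in $\Lambda_\ell$ and $y_0$ is independent and uniform on that face. Let $B_\ell$ be the average over $y$ of $\ell^{-1}\tau_{-y}\partial_y^+\bar\Psi$. By \eqref{eq:add}, $B_\ell$ converges weakly in $L^2(\Q)$ along a subsequence, say to $B$.

For fixed $v\in\Z^d$, the laws of $y$ and $y-v$ are at total variation distance $O(1/\ell)$. Together with \eqref{eq:yy} and \eqref{eq:add}, this shows that $\tau_vB=B$ on $H_0\cap H_v$. So $\tau_vB$ takes the same value at all sites $v$ that are not full, and such sites exist almost surely. This common value is translation invariant, hence constant by ergodicity. Thus $B$ is constant on $H_0$. We choose one subsequence for all $2d$ faces.

\emph{Step 3: localization.} Put $\Psi_z=\Q(\bar\Psi\mid\cF_{z+\Lambda_\ell})$ and $F=\ell^{-2d}\sum_{z\in\Lambda_\ell}\Psi_z$. The function $F$ is an $L^2$-limit of local functions of the same finitely many occupation variables, so $\nabla\Gamma_F\in\cH_0$. Its $i$-th component is
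\[
\ell^{-2d}\sum_z\sum_x\tau_{-x}\nabla_{x,i}\Psi_z.
\]
We split the sum according to whether the jump $x\to x+e_i$ stays inside, enters or leaves $z+\Lambda_\ell$.

An inside term equals $\Q(w_i\,\tau_{-x}\ind_G\mid\cF_{z-x+\Lambda_\ell})$. By martingale convergence and $\Q(G)\to1$, the inside part converges to $w_i$ in $L^2$.

For a jump entering at $y=z+y_0$, we have $\nabla_{x,i}\Psi_z=\partial_y^+\Psi_z$. The entering part is therefore the translate by $e_i$ of the average of
\[
\ell^{-1}\,\Q\big(\tau_{-y}\partial_y^+\bar\Psi\mid\cF_{\Lambda_\ell-y_0}\big),
\]
which is bounded in $L^2$. Test this average against a local $f$ supported in $H_0$. Except for a fraction $O(1/\ell)$ of the points $y_0$, the function $\Q(f\mid\cF_{\Lambda_\ell-y_0})$ equals the conditional expectation $f^+$ of $f$ given $\omega$ and the occupation variables in the half-space $\{v_i\geq0\}$. The pairing thus converges to $\Q(f^+B)$, which is a constant times $\Q(f)$. So the entering part converges weakly to a constant.

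For a leaving jump, $\nabla_{x,i}\Psi_z(\eta)=-\partial_x^+\Psi_z(\eta-\delta_x)$, and the same argument applies. Hence $\nabla\Gamma_F$ converges weakly to $w$ plus a constant vector. Since $\cH_0$ is weakly closed, the proof is complete.
\end{proof}

The constant part of a closed form can be read off from exchanges between distant sites of equal type. Fix a type $b$ and a direction $i$, and write $\chi_b=\chi_b(\theta)$. Call a translate of $\Lambda_\ell$ \emph{rich} if it contains at least $\cP(b)\ell^d/2$ sites of type $b$. The probability $\beta_\ell$ that $\Lambda_\ell$ is not rich tends to zero. For closed $w$, set
\[
\mathcal T_\ell(w)=\frac1{2\chi_b\ell}\,\Q\Big(\ind_{\{\Lambda_\ell,\ \Lambda_\ell+\ell e_i\text{ rich}\}}\operatorname{av}_{y,y'}\big(\eta(y)-\eta(y')\big)\,w(\eta\to S_{y,y'}\eta)\Big).
\]
Here the average is over the sites $y\in\Lambda_\ell$ and $y'\in\Lambda_\ell+\ell e_i$ of type $b$.

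\begin{lemma}\label{le:slope}
If $w\in p+\cH_0$ with $p\in\R^d$, then $\mathcal T_\ell(w)\to p_i$ and $|p_i|\leq C\|w\|$. In particular, $D$ is positive definite.
\end{lemma}

\begin{proof}
Once the outside configuration is fixed, a closed $w$ has a primitive in any finite box. By Lemma \ref{le:move}, the function $w(\eta\to S_{y,y'}\eta)\ind_{\{\omega_y=\omega_{y'}=b\}}$ then has $L^2(\Q)$-norm at most $C\ell\|w\|$. For rich boxes, the weights in the average are at most $C\ell^{-2d}$. Hence $|\mathcal T_\ell(w)|\leq C\|w\|$ uniformly in $\ell$.

If $w=\nabla\Gamma_F$ with $F$ local, then $|w(\eta\to S_{y,y'}\eta)|\leq C_F$, so $\mathcal T_\ell(w)\to0$. By the uniform bound, this extends to all of $\cH_0$.

If $w=p$, then $w(\eta\to S_{y,y'}\eta)=(\eta(y)-\eta(y'))\,p\cdot(y'-y)$. Given $\omega$, the square of $\eta(y)-\eta(y')$ has mean $2\chi_b$. By the ergodic theorem, $\ell^{-1}\operatorname{av}(y'-y)\to e_i$ in probability. Thus $\mathcal T_\ell(p)\to p_i$.
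\end{proof}

\subsection{Two-scale limits}\label{se:two}

In this subsection, $g=g_N\geq0$ is a sequence with $\pi(g^2)=1$ and
\begin{equation}\label{eq:small}
J:=J(g_N)=o(N^d).
\end{equation}
Put $u=g^2$. By \eqref{eq:conc}, \eqref{eq:erg} and $\theta_N\to\theta$, every local $f$ satisfies
\begin{equation}\label{eq:loceq}
N^{-d}\sum_x\pi(u\,\tau_xf)\longrightarrow\Q(f).
\end{equation}
For smooth $\psi$ and local $h=(h_1,\dots,h_d)$, define
\[
\Xi_N^\psi(h)=N^{1-d/2}J^{-1/2}\sum_{x,i}\psi(\tfrac xN)\,\pi\big(\tau_x(r_ih_i)\,\nabla_{x,i}u\big).
\]
Factoring $\nabla_{x,i}u$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:CS}
|\Xi_N^\psi(h)|^2\leq2\|\psi\|_\infty^2\,N^{-d}\sum_{x,i}\pi\Big(\tau_x(r_ih_i^2)\big(u(\eta)+u(\eta^{x,x+e_i})\big)\Big).
\end{equation}
This bound does not use \eqref{eq:small}, and its right-hand side is at most $C\|\psi\|_\infty^2\|h\|_\infty^2$.

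The Jacobian of a jump is a local function, and it is the same under $\pi$ and under $\nu^\omega_\theta$. After a change of variables, \eqref{eq:loceq} therefore shows that the right-hand side of \eqref{eq:CS} tends to $4\|\psi\|_\infty^2\|h\|^2$. The local functions form a space of countable dimension, dense in $\cH$. Along a subsequence, there is thus $w\in\cH$ with
\begin{equation}\label{eq:w}
\Xi^\psi_N(h)\to\langle h,w\rangle\quad\text{for all local }h,\qquad\|w\|\leq2\|\psi\|_\infty.
\end{equation}

\begin{proposition}\label{pr:two}
The limit $w$ belongs to $p+\cH_0$ for some $p\in\R^d$. Along the same subsequence,
\[
J^{-1/2}\,\pi\big(u\,Y(\partial_i\psi)\big)\longrightarrow-\chi\,p_i,\qquad i=1,\dots,d.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: $w$ is closed.} Let $E$ be a cylinder set fixing $(\omega,\eta)$ in a box. Let $T$ be a finite sequence of nearest-neighbor jumps in that box which can be performed on $E$. Write $T_x$ for its translate by $x$, and $w(T)$ for the sum of $w$ along $T$. Then
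\begin{equation}\label{eq:path}
N^{1-d/2}J^{-1/2}\sum_x\psi(\tfrac xN)\,\pi\big(\tau_x\ind_E\,(u\circ T_x-u)\big)\longrightarrow\Q\big(\ind_E\,w(T)\big).
\end{equation}
To see this, write $u\circ T_x-u$ as a telescoping sum. After a change of variables, each jump contributes a term $\Xi_N^\psi(h)$ with $h$ local, except that the argument of $\psi$ is shifted by $O(1/N)$. The shift is negligible by \eqref{eq:CS}. Undoing the same change of variables under $\Q$ turns $\langle h,w\rangle$ into the contribution of that jump to the right-hand side.

If $T$ is a cycle, the left-hand side of \eqref{eq:path} vanishes, also for all finer cylinders. So $w$ is closed, and Proposition \ref{pr:closed} provides $p$.

\emph{Step 2: a chemical potential.} Fix a type $b$. For sites $y$ of that type, let
\[
\Theta(y)=\chi_b^{-1}\,\pi\big(u\,(\eta(y)-m_b(\theta_N))\big).
\]
If $y'$ also has type $b$, then $S_{y,y'}$ preserves $\pi$, and so
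\begin{equation}\label{eq:swap}
\Theta(y')-\Theta(y)=\frac1{2\chi_b}\,\pi\big((u\circ S_{y,y'}-u)\,(\eta(y)-\eta(y'))\big).
\end{equation}
The right-hand side is at most $C\Delta_g(y,y')$ in absolute value. Give each edge $\{x,x'\}$ of the torus the length $C\Delta_g(x,x')$, with $C$ large, and let $\operatorname{dist}$ be the resulting path pseudometric. By Lemma \ref{le:move}, $\Theta$ is $1$-Lipschitz for $\operatorname{dist}$. We extend it to all sites by
\[
\Theta(x)=\min\{\Theta(y)+\operatorname{dist}(x,y):\ \omega_y=b\}.
\]
The extension is still $1$-Lipschitz. Therefore
\begin{equation}\label{eq:H1}
\sum_{x\sim x'}(\Theta(x)-\Theta(x'))^2\leq CJ/N^2,\qquad\sum_x\Theta(x)^2\leq CJ.
\end{equation}
For the second bound we used the Poincar\'e inequality on $\T_N^d$ and two further facts. The sites of type $b$ have positive density, and by \eqref{eq:conc} the average of $\Theta$ over them is $O((J/N^d)^{1/2})$.

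\emph{Step 3: its gradient is $p$.} Let $\Theta_\ell(x)$ be the average of $\Theta$ over the sites of type $b$ in $x+\Lambda_\ell$ if this box is rich, and over the whole box otherwise. Consider
\[
X_{N,\ell}=N^{1-d/2}J^{-1/2}\sum_x\psi(\tfrac xN)\,\frac{\Theta_\ell(x+\ell e_i)-\Theta_\ell(x)}{\ell}.
\]
By \eqref{eq:swap} and \eqref{eq:path}, the contribution of the sites $x$ for which both boxes are rich converges to $\mathcal T_\ell(w)$.

For every $x$, the averaging weights are at most $C\ell^{-d}$. By the Poincar\'e inequality in the union of the two boxes, the square of the difference quotient is at most $C\ell^{-d}$ times the energy of $\Theta$ in that union. By \eqref{eq:erg} and \eqref{eq:H1}, the remaining sites thus contribute at most $C\sqrt{\beta_\ell}+o(1)$.

On the other hand, $\sum_x(\Theta_\ell(x)-\Theta(x))^2\leq C_\ell J/N^2$. Summation by parts and \eqref{eq:H1} give, for fixed $\ell$,
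\[
X_{N,\ell}=-(N^dJ)^{-1/2}\sum_x\partial_i\psi(\tfrac xN)\,\Theta(x)+o(1).
\]
Letting $\ell\to\infty$ after $N\to\infty$ and using Lemma \ref{le:slope}, we obtain
\begin{equation}\label{eq:grad}
(N^dJ)^{-1/2}\sum_x\partial_i\psi(\tfrac xN)\,\Theta(x)\longrightarrow-p_i.
\end{equation}

\emph{Step 4: summation over types.} Insert the factor $\ind_{\{\omega_x=b\}}-\cP(b)$ into the sum in \eqref{eq:grad}. By \eqref{eq:H1}, replacing this factor by its average over $x+\Lambda_\ell$ changes the expression by $O(C_\ell/N)$. After the replacement, the Cauchy--Schwarz inequality, \eqref{eq:H1} and the ergodic theorem show that the expression vanishes as $N\to\infty$ and then $\ell\to\infty$. Hence
\[
(N^dJ)^{-1/2}\sum_{x:\,\omega_x=b}\partial_i\psi(\tfrac xN)\,\Theta(x)\longrightarrow-\cP(b)\,p_i.
\]
The vector $p$ does not depend on $b$. Multiplying by $\chi_b$ and summing over $b$ concludes the proof.
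\end{proof}

\subsection{Proof of Theorem \ref{th:lr}}

Choose $F_j$ so that $h^j=e_j+\nabla\Gamma_{F_j}$ satisfies
\[
2\sum_j\|\partial_j\phi\|_\infty\,\|h^j-\Pi e_j\|\leq\eps/2.
\]
We may assume $g\geq0$, because $I(|g|)\leq I(g)$. By Taylor's formula,
\[
\nabla_{x,i}\big(Y(\phi)+Z_N\big)=N^{-d/2-1}\Big(\sum_j\partial_j\phi(\tfrac xN)\,\tau_xh^j_i+O(N^{-1})\Big).
\]
Reversibility, together with the Cauchy--Schwarz inequality for the error term, gives
\begin{equation}\label{eq:R}
\frac{\pi(uR_N)}{\sqrt J}=-\sum_j\Xi_N^{\partial_j\phi}(h^j)-\sum_{i,j}D_{ij}\,\frac{\pi(u\,Y(\partial_i\partial_j\phi))}{\sqrt J}+O(N^{-1}).
\end{equation}
By \eqref{eq:CS} and \eqref{eq:conc}, this is bounded in absolute value by a constant $C_1$, uniformly in $g$.

Suppose that the theorem fails for these $F_j$. Then \eqref{eq:lr} is violated along a sequence $g_N$, with constants $C=C_N\to\infty$. This forces $C_N(J/N^d)^{1/2}\leq C_1$, so \eqref{eq:small} holds.

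Pass to a subsequence along which \eqref{eq:w} holds for each $\psi=\partial_j\phi$, with limit $w^j\in p^j+\cH_0$. By \eqref{eq:GK},
\[
\langle\Pi e_j,w^j\rangle=\langle\Pi e_j,\Pi p^j\rangle=\chi\sum_iD_{ij}\,p_i^j.
\]
By Proposition \ref{pr:two}, the right-hand side of \eqref{eq:R} therefore converges to $-\sum_j\langle h^j-\Pi e_j,w^j\rangle$. This has absolute value at most $\eps/2$, which contradicts the violation of \eqref{eq:lr}. \qed

\section{Proof of cutoff}\label{se:cut}

We write $\mathbf Y_t=\mathbf Y(\eta_t)$. In this section, $\|\cdot\|_2$ is the norm of $L^2(\pi)$, and densities are taken with respect to $\pi$.

\subsection{One unit of diffusive time}

\begin{proposition}\label{pr:step}
Fix $M$, $\eps>0$ and $K'<\infty$. There are $\delta_0,c>0$ such that the following holds for all large $N$ and all $a\in[\frac12\log N,\delta_0N^{d/2}]$. The event
\[
\sup_{t\in[0,1]}|\mathbf Y_t-e^{-t\mathsf A}\mathbf Y_0|>\eps a
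\]
is contained in the union of two events $\mathcal A$ and $\mathcal B$ which satisfy
\[
\P_\pi(\mathcal A)\leq e^{-K'a^2},\qquad\max_\eta\P_\eta(\mathcal B)\leq e^{-ca^2}.
\]
\end{proposition}

\begin{proof}
Powers of $N$ are $e^{o(a^2)}$, so it is enough to treat one mode $\phi$, with eigenvalue $\lambda_m$. Let $\eps_1=\eps/10$. Apply Theorem \ref{th:lr} with a precision $\eps_2$ such that $\eps_1^2/(2\eps_2^2)>K'$. Dynkin's formula gives
\begin{equation}\label{eq:dyn}
Y_t(\phi)-Y_0(\phi)+\lambda_m\int_0^tY_s(\phi)\,ds=\int_0^tR_N(\eta_s)\,ds+Z_N(\eta_0)-Z_N(\eta_t)+\mathcal M_t,
\end{equation}
where $\mathcal M$ is a martingale. If the right-hand side is at most $5\eps_1a$ in absolute value on $[0,1]$, solving the linear equation gives $|Y_t(\phi)-e^{-\lambda_mt}Y_0(\phi)|\leq\eps a$ on $[0,1]$. We estimate the terms in turn.

\emph{The integral.} The Feynman--Kac bound \cite[Appendix 1, Lemma 7.2]{KL} states that
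\[
\log\E_\pi\exp\Big(\beta\int_0^tR_N(\eta_s)\,ds\Big)\leq t\sup_{\pi(g^2)=1}\big\{\beta\,\pi(g^2R_N)-I(g)\big\}.
\]
Take $\beta=\pm\eps_1a/\eps_2^2$. Choose $\delta_0\leq1$ so small that $C|\beta|N^{-d/2}\leq\frac12$, where $C$ is the constant in \eqref{eq:lr}. The supremum is then at most $\beta^2\eps_2^2/2+\log N$. Hence, for each $t\leq1$,
\[
\P_\pi\Big(\Big|\int_0^tR_N(\eta_s)\,ds\Big|>\eps_1a\Big)\leq2N\exp\Big(-\frac{\eps_1^2a^2}{2\eps_2^2}\Big).
\]
Since $|R_N|\leq N^C$, a union bound over a grid of polynomial size controls the supremum over $t$, at level $2\eps_1a$.

\emph{The corrector.} By Lemma \ref{le:conc}, $\pi(|Z_N|>\eps_1a)\leq N^Ce^{-cN^2a^2}$. The total jump rate is at most $CN^{d+2}$, so the stationary process visits a set $E$ during $[0,1]$ with probability at most $CN^{d+2}\pi(E)$. Together with the previous estimate, this defines $\mathcal A$.

\emph{The martingale.} The jumps of $\mathcal M$ have size $O(N^{-d/2-1})$. Thus $\exp(s\mathcal M_t-Cs^2t)$ is a supermartingale for $|s|\leq N^{d/2}$, from any initial configuration. The event $\mathcal B=\{\sup_{t\leq1}|\mathcal M_t|>\eps_1a\}$ therefore has the required probability.
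\end{proof}

\subsection{Iteration down to the fluctuation scale}

Set $\vartheta=e^{-2\lambda}$, and choose $\eps_0>0$ with $2e^{-4/\eps_0}\leq\vartheta^2/8$. Let $M$ and $C_0$ be given by Proposition \ref{pr:def} for $\eps_0$. Increase $M$ so that $\mathbf Y$ contains all modes with $\lambda_m=\lambda$.

Let $P^{(b)}$ denote the time-one semigroup killed outside $\{|\mathbf Y|\leq b\}$. For a sub-probability density $f$ with $\|f\|_2\leq e^h$ and $h\geq0$, Lemma \ref{le:hyp} gives
\begin{equation}\label{eq:kill}
\|P^{(b)}f\|_2\leq\exp\big(C_0(b^2+\log N)+\vartheta^2h/8\big).
\end{equation}
Fix any $K\geq256\,C_0/\vartheta^2$. For $0<\eps<1-e^{-\lambda}$ and $\delta>0$, define the \emph{amplitudes}
\[
A_0=\delta N^{d/2},\qquad A_{n+1}=\max\{|\mathbf Y_{n+1}|,\ \vartheta A_n,\ \log N\},
\]
and the events
\[
\cG_n=\{|\mathbf Y_0|\leq A_0\}\cap\bigcap_{j<n}\Big\{\sup_{t\in[0,1]}|\mathbf Y_{j+t}-e^{-t\mathsf A}\mathbf Y_j|\leq\eps A_j\Big\}.
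\]
On $\cG_{n+1}$ we have
\begin{equation}\label{eq:amp}
\vartheta A_n\leq A_{n+1}\leq\max\{(e^{-\lambda}+\eps)A_n,\ \log N\}\leq A_n.
\end{equation}
For $a$ a power of two, let $f_{n,a}$ be the density of the law of $\eta_n$ restricted to the event $\cG_n\cap\{a\leq A_n<2a\}$. Only the $O(\log N)$ values $a\in[\frac12\log N,A_0]$ occur.

\begin{proposition}\label{pr:iter}
For every such $\eps$ there is $\delta_0>0$ such that the following holds for $\delta\leq\delta_0$ and large $N$. If the initial density $f$ satisfies $\|f\|_2\leq e^{KA_0^2/4}$, then, for all $n\leq\log^2N$ and all $a$,
\[
\|f_{n,a}\|_2\leq e^{Ka^2},\qquad\P(\cG_n^c)\leq\P(|\mathbf Y_0|>A_0)+N^{-1}.
\]
\end{proposition}

\begin{proof}
We prove the first bound by induction on $n$. For $n=0$ it holds because $a>A_0/2$.

On $\cG_{n+1}\cap\{a\leq A_n<2a\}$, the process stays in $\{|\mathbf Y|\leq4a\}$ during $[n,n+1]$. If in addition $A_{n+1}<2a'$, then $a<2a'/\vartheta$. By the Markov property and reversibility,
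\[
f_{n+1,a'}\leq\sum_{a<2a'/\vartheta}P^{(4a)}f_{n,a}.
\]
By \eqref{eq:kill} and the induction hypothesis, each summand has norm at most
\[
\exp\Big(\Big(\frac{64\,C_0}{\vartheta^2}+\frac K2\Big)a'^2+C_0\log N\Big)\leq N^{C_0}\,e^{3Ka'^2/4}.
\]
There are $O(\log N)$ summands, and $a'\geq\frac12\log N$. This closes the induction for large $N$, uniformly in $n$.

Now take $\delta_0$ from Proposition \ref{pr:step}, with $K'=2K+2$. The Markov property and the Cauchy--Schwarz inequality give
\begin{align*}
\P\big(\cG_n\setminus\cG_{n+1},\ a\leq A_n<2a\big)&\leq\|f_{n,a}\|_2\,\P_\pi(\mathcal A)^{1/2}+\max_\eta\P_\eta(\mathcal B)\\
&\leq e^{-a^2}+e^{-ca^2}.
\end{align*}
Summing over $a\geq\frac12\log N$ and over $n\leq\log^2N$ proves the second bound.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

Positive definiteness was shown in Lemma \ref{le:slope}. By Proposition \ref{pr:lsi} and Lemma \ref{le:hyp}, every sub-probability density with $\|f\|_2\leq e^h$, $h\geq0$, satisfies
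\begin{equation}\label{eq:hc}
\|P_tf\|_2\leq\exp(2e^{-ct}h).
\end{equation}

\emph{Upper bound.} Fix a small $\eps$, and take $\delta=\delta_0$ from Proposition \ref{pr:iter}. A point mass has a density of norm at most $e^{CN^d}$. By Lemma \ref{le:conc}, $\pi(|\mathbf Y|>A_0)\leq e^{-c\delta^2N^d}$.

By \eqref{eq:hc} and the Cauchy--Schwarz inequality, there is thus a time $T$, independent of $N$, with the following property. From any initial configuration, the density at time $T$ has norm at most $e^{KA_0^2/4}$, and it gives mass $o(1)$ to $\{|\mathbf Y|>A_0\}$.

Apply Proposition \ref{pr:iter} from time $T$, with
\[
n=\Big\lceil\frac{d\log N}{2\,|\log(e^{-\lambda}+\eps)|}\Big\rceil.
\]
By \eqref{eq:amp}, $A_n=\log N$ on $\cG_n$. The law at time $T+n$ is therefore the sum of a measure of mass $o(1)$ and a measure with density $f$ such that $\|f\|_2\leq e^{K\log^2N}$.

By \eqref{eq:hc}, $\|P_sf\|_2\leq e$ for $s=C\log\log N$. The Poincar\'e inequality then gives $\|P_{2s}f-\pi(f)\|_2\to0$. So the total variation distance at time $T+n+2s$ tends to zero, uniformly in the initial configuration. Letting $\eps\downarrow0$ proves the upper bound.

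\emph{Lower bound.} Write $\mathbf Y=(\mathbf Y',\mathbf Y'')$, where $\mathbf Y'$ collects the modes with $\lambda_m=\lambda$. Let $\lambda''>\lambda$ be a lower bound for the eigenvalues of the other modes. Take $\eps$ so small that
\[
e^{-\lambda}-2\eps\geq\max\{e^{-\lambda''}+2\eps,\ \vartheta\}.
\]

We first construct an initial law. Let $\phi$ be one of the modes in $\mathbf Y'$, let $\mathbf e$ be the corresponding unit vector, and set $s=3\delta/(4\chi)$. Let $\tilde\nu$ be the product measure with chemical potential $\theta'+s\phi(x/N)$ at site $x$, where $\theta'$ is chosen so that the mean number of particles is $k_N$. By monotonicity, $|\theta'-\theta_N|\leq\sqrt2\,s$. Let $\tilde\pi$ be $\tilde\nu$ conditioned on having $k_N$ particles.

By Taylor's formula and \eqref{eq:erg},
\[
N^{-d/2}\,\tilde\nu(\mathbf Y)=\tfrac34\delta\,\mathbf e+O(\delta^2)+o(1).
\]
Hoeffding's inequality and the first statement of Lemma \ref{le:conc} show that, for small $\delta$, with $\tilde\pi$-probability tending to one,
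\begin{equation}\label{eq:cone}
|\mathbf Y_n''|\leq|\mathbf Y_n'|,\qquad|\mathbf Y_n|\leq A_n\leq2|\mathbf Y_n'|
\end{equation}
holds for $n=0$. By the same lemma,
\[
\Big\|\frac{d\tilde\pi}{d\pi}\Big\|_2^2\leq N^C\,\nu\Big(\Big(\frac{d\tilde\nu}{d\nu}\Big)^2\Big)\leq e^{C_2A_0^2},
\]
where $C_2$ depends neither on $\delta$ nor on $\eps$. We take $K\geq2C_2$, so that Proposition \ref{pr:iter} applies for small $\delta$.

Suppose that \eqref{eq:cone} holds at time $n$ and that $\cG_{n+1}$ occurs. Then
\[
|\mathbf Y'_{n+1}|\geq(e^{-\lambda}-2\eps)\,|\mathbf Y'_n|,\qquad|\mathbf Y''_{n+1}|\leq(e^{-\lambda''}+2\eps)\,|\mathbf Y_n'|.
\]
By the choice of $\eps$, \eqref{eq:cone} holds at time $n+1$, provided that $|\mathbf Y'_{n+1}|\geq\log N$. By induction, with probability tending to one, $|\mathbf Y'_n|\geq\log N$ at time
\[
n=\Big\lfloor\frac{\log\big(A_0/(2\log N)\big)}{|\log(e^{-\lambda}-2\eps)|}\Big\rfloor.
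\]
On the other hand, $\pi(|\mathbf Y'|\geq\log N)\leq N^Ce^{-c\log^2N}\to0$. The total variation distance at time $n$, starting from $\tilde\pi$, thus tends to one. By convexity, so does the worst-case distance. Letting $\eps\downarrow0$ and undoing the time change by $N^2$ completes the proof. \qed

\appendix

\section{Moving particles and the logarithmic Sobolev inequality}\label{ap:lsi}

\subsection{Proof of Lemma \ref{le:move}}

Write $\Delta=\Delta_g$. Consider three sites with a given total number of particles. There are finitely many such systems, and each is irreducible under jumps along two of its three pairs of sites. Their Poincar\'e inequalities give
\begin{equation}\label{eq:three}
\Delta(x,z)\leq C\big(\Delta(x,y)+\Delta(y,z)\big).
\end{equation}

Next, let $y_0,\dots,y_p$ be distinct sites of one type. Let $\bar g$ be the conditional expectation in the definition of $\Delta(y_0,y_1)$. Compose the exchanges $S_{y_{j-1},y_j}$, $2\leq j\leq p$, into a map $S$ with $(S\eta)(y_1)=\eta(y_p)$. Then $\bar g\circ S$ depends on $\eta(y_0)$ and $\eta(y_p)$ only through their sum. All the exchanges preserve $\mu$, so
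\begin{equation}\label{eq:same}
\Delta(y_0,y_p)\leq\|g-\bar g\circ S\|\leq\|g-g\circ S\|+\|g-\bar g\|\leq2\sum_{j=1}^p\Delta(y_{j-1},y_j).
\end{equation}

We now argue by induction on the number $s$ of types occurring among $x_0,\dots,x_n$. Let $C_s$ be the best constant for at most $s$ types, with $C_0=0$. Let $y_0=x_0,y_1,\dots,y_p$ be the successive sites with the type of $x_0$.

The sites strictly between $y_{j-1}$ and $y_j$ involve at most $s-1$ types. By \eqref{eq:three}, used twice, $\Delta(y_{j-1},y_j)$ is at most $C(1+C_{s-1})$ times the sum of $\Delta$ over the steps from $y_{j-1}$ to $y_j$. The same holds for $\Delta(y_p,x_n)$. By \eqref{eq:same} and \eqref{eq:three}, $C_s\leq C(1+C_{s-1})$. Since $s\leq|\mathcal S|$, the lemma follows. \qed

\subsection{Proof of Proposition \ref{pr:lsi}}

We use two known results.
\begin{itemize}
\item Independent log-concave variables conditioned on their sum are negatively associated \cite{JP}. In particular, $\mu(\prod_xf_x)\leq\prod_x\mu(f_x)$ for non-negative one-site functions $f_x$ that are all increasing or all decreasing.
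\item The uniform measure $\mathsf u$ on the arrangements of $j$ particles in $m$ slots, with at most one particle per slot, satisfies \cite[Theorem 5]{LY}
\begin{equation}\label{eq:LY}
\Ent_{\mathsf u}(g^2)\leq CW\sum_{\{v,v'\}}\mathsf u\big((g\circ S_{v,v'}-g)^2\big),\qquad W=\frac1m\log\frac{m^2}{j(m-j)}.
\end{equation}
\end{itemize}
We set $W=0$ if $j\in\{0,m\}$, so that $W\leq1$ always.

\emph{Step 1: subadditivity of entropy.} Let $\mu$ be any log-concave product measure on $\prod_x\{0,\dots,\alpha_x\}$ conditioned on its sum. Let $\mu'\ll\mu$ be a probability measure with relative entropy $H$. Put $\Phi(a|b)=a\log(a/b)-a+b$. We claim that
\begin{equation}\label{eq:sub}
\sum_{x,n}\Phi\big(\mu'(\eta(x)=n)\,\big|\,\mu(\eta(x)=n)\big)\leq C(\mathfrak c)\,H.
\end{equation}
Fix $n$, and let $E_x=\{\eta(x)\geq n\}$ for all $x$, or $E_x=\{\eta(x)\leq n\}$ for all $x$. Separate the real numbers $t_x$ according to their sign. The Cauchy--Schwarz inequality and negative association give
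\[
\log\mu\big(e^{\sum_xt_x\ind_{E_x}}\big)\leq\frac12\sum_x\mu(E_x)\,(e^{2t_x}-1).
\]
Using the entropy inequality and optimizing over $(t_x)$, we get $\sum_x\Phi(\mu'(E_x)|\mu(E_x))\leq2H$.

The marginals of $\mu$ are log-concave, hence unimodal. If $n$ is at least the mode at $x$, then $\mu(\eta(x)\geq n)\leq(\mathfrak c+1)\,\mu(\eta(x)=n)$. Also, $\Phi(a|b)$ is comparable to $|a-b|\log(1+|a-b|/b)$. The term $(x,n)$ in \eqref{eq:sub} is therefore at most a constant times the sum of the terms for $\{\eta(x)\geq n\}$ and $\{\eta(x)\geq n+1\}$. Below the mode we use the lower tails. This proves \eqref{eq:sub}.

\emph{Step 2: revealing sites.} Choose $c,T>0$, depending only on the model, such that
\[
q_x(n):=c\binom{\alpha_x}{n}\Big/\gamma_{\omega_x}(n)\in[e^{-T},1].
\]
Sample $\eta$ from $\mu$. Independently at each site, reveal $\eta(x)$ at rate $-\log q_x(\eta(x))\leq T$.

Let $\mu_t$ be the conditional law of $\eta$ given all observations up to time $t\leq1$. On the unrevealed sites it is a conditioned product measure. Its weights are proportional to $\gamma_{\omega_x}(n)^{1-t}\binom{\alpha_x}{n}^t$, and so they are log-concave.

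Let $f=g^2$. The martingale $\mu_t(f)$ jumps to $\mu_t(f\mid\eta(x)=n)$ at rate at most $T\mu_t(\eta(x)=n)$. We have $\E\Ent_{\mu_t}(f)=\mu(f\log f)-\E[\mu_t(f)\log\mu_t(f)]$. Hence
\begin{align*}
-\frac d{dt}\E\Ent_{\mu_t}(f)&\leq T\,\E\sum_{x,n}\mu_t(\eta(x)=n)\,\Phi\big(\mu_t(f\mid\eta(x)=n)\,\big|\,\mu_t(f)\big)\\
&\leq CT\,\E\Ent_{\mu_t}(f),
\end{align*}
where we used \eqref{eq:sub} with $\mu'$ proportional to $f\mu_t$. It follows that $\Ent_\mu(f)\leq C\,\E\Ent_{\mu_1}(f)$.

\emph{Step 3: conclusion.} The measure $\mu_1$ has binomial weights. It is thus the image of a uniform arrangement of $j$ particles in $m$ slots, where each unrevealed site $x$ has $\alpha_x$ slots. By \eqref{eq:LY},
\[
\Ent_\mu(g^2)\leq C\sum_{x\neq y}\mu\Big(\E[W\mid\eta]\,\ind_{\{x\to y\text{ possible}\}}\big(g(\eta^{x,y})-g(\eta)\big)^2\Big).
\]
The number of particles is regular, so at least $\kappa|Q|/\mathfrak c$ sites are non-empty and at least as many are non-full. Given $\eta$, the sites remain unrevealed independently, each with probability at least $e^{-T}$. Hence $\min\{j,m-j\}\geq c|Q|$ outside an event of probability at most $2e^{-c|Q|}$. This gives $\E[W\mid\eta]\leq C/|Q|$, and therefore
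\[
\Ent_\mu(g^2)\leq\frac C{|Q|}\sum_{x\neq y}\Delta_g(x,y)^2.
\]
Finally, apply Lemma \ref{le:move} to the paths that adjust the coordinates one after the other. They have length $O(\ell)$, and each edge lies on $O(\ell^{d+1})$ of them. The Cauchy--Schwarz inequality concludes the proof. \qed

\section{Proofs of auxiliary results}\label{ap:aux}

\subsection{Proof of Lemma \ref{le:conc}}

Let $S$ denote the sum. Since its mean is the integer $n$,
\[
\P(S<n)\leq\E(n-S)_+=\E(S-n)_+\leq\mathfrak c|Q|\,\P(S\geq n).
\]
So some value at least $n$ has probability at least $(1+\mathfrak c|Q|)^{-2}$. By symmetry, so does some value at most $n$. The law of $S$ is log-concave, hence unimodal, and the first claim follows.

The bound on $\nu(e^V)$ is the bounded differences inequality. If $\pi(g^2)=1$, the entropy inequality and Proposition \ref{pr:lsi} give
\[
s\,\pi(g^2V)\leq\Ent_\pi(g^2)+\log\pi(e^{sV})\leq CJ(g)+C_fs^2\sum_xa_x^2.
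\]
Optimizing over $s\in\R$ yields \eqref{eq:conc}. \qed

\subsection{Proof of Proposition \ref{pr:def}}

Let $\pi(g^2)=1$. Cut the torus into $M_0^d$ boxes $Q$ whose sides differ by at most one. Let $n_Q$ be the number of particles in $Q$, and put
\[
V_Q=\frac{(n_Q-\nu(n_Q))^2}{|Q|}.
\]
If $n_Q$ is not regular, then $V_Q\geq\kappa^2|Q|$. We split $\Ent_\pi(g^2)$ into the mean conditional entropy given $(n_Q)_Q$ and the entropy of $\pi(g^2\mid(n_Q)_Q)$.

Given $(n_Q)_Q$, the measure $\pi$ is a product of canonical measures $\mu_Q$, and entropy tensorizes. If $n_Q$ is regular, we apply Proposition \ref{pr:lsi}. Otherwise we use that every configuration has $\mu_Q$-probability at least $e^{-C|Q|}$, so that $\Ent_{\mu_Q}(g^2)\leq C|Q|\,\mu_Q(g^2)$. The first part is therefore at most
\[
CM_0^{-2}I(g)+C\sum_Q\pi(g^2V_Q).
\]

The second part is at most the mean, under $g^2\pi$, of minus the logarithm of the $\pi$-probability of the observed block counts. This probability is at least the product over $Q$ of the $\nu$-probabilities of the observed values of $n_Q$. We claim that each factor is at least $N^{-C}e^{-CV_Q}$.

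For a non-regular value the claim follows from the lower bound $e^{-C|Q|}$. For a regular value $n$, choose $\theta'$ so that $n_Q$ has mean $n$ under $\nu^{\omega^N}_{\theta'}$. Then $\theta'$ lies in a fixed compact set, and $|\theta'-\theta_N|\leq C|n-\nu(n_Q)|/|Q|$. On $\{n_Q=n\}$, the logarithm of the density of the tilted law on $Q$ equals its relative entropy, which is at most $C|Q|(\theta'-\theta_N)^2$. Lemma \ref{le:conc} now gives the claim. Altogether,
\begin{equation}\label{eq:block}
\Ent_\pi(g^2)\leq CM_0^{-2}I(g)+C\sum_Q\pi(g^2V_Q)+CM_0^d\log N.
\end{equation}
Fix $M_0$ so that $CM_0^{-2}\leq\eps/2$.

We have $V_Q=Y(\phi_Q)^2$, where $\phi_Q(x/N)=(N^d/|Q|)^{1/2}\ind_Q(x)$. Given $\eps'>0$, write $\phi_Q=p_Q+\xi_Q$. Here $p_Q$ is a trigonometric polynomial independent of $N$, and $N^{-d}\sum_x\xi_Q(x/N)^2\leq\eps'$ for large $N$. Since $Y(1)=0$, we have $Y(p_Q)^2\leq C|\mathbf Y^M|^2$ for a suitable $M$.

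By Lemma \ref{le:conc}, $\nu(\exp(c\,Y(\xi_Q)^2/\eps'))\leq2$. The entropy inequality then gives
\[
\pi\big(g^2\,Y(\xi_Q)^2\big)\leq C\eps'\big(\Ent_\pi(g^2)+\log N\big).
\]
If $\eps'M_0^d$ is small enough, these terms contribute at most $\frac12\Ent_\pi(g^2)+\log N$ to \eqref{eq:block}. The entropy term is absorbed into the left-hand side. \qed

\subsection{Proof of Lemma \ref{le:hyp}}

This is Gross's argument \cite{Gross}. Let $f_s=P_s^Ef$, extended by zero outside $E$, and let $q=q(s)=1+e^{4(s-t)/\eps}$. Write $I(\cdot,\cdot)$ for the bilinear form of $I$. The Stroock--Varopoulos inequality states that $I(f_s,f_s^{q-1})\geq4(q-1)q^{-2}I(f_s^{q/2})$. Since $q'=4(q-1)/\eps$, we obtain
\[
\frac d{ds}\log\|f_s\|_q=\frac{q'q^{-2}\Ent_\pi(f_s^q)-I(f_s,f_s^{q-1})}{\pi(f_s^q)}\leq B\,\frac{q'}{q^2}.
\]
Integrating gives $\|f_t\|_2\leq e^B\|f\|_p$, with $p=1+e^{-4t/\eps}$. By H\"older's inequality and $\pi(f)\leq1$,
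\[
\|f\|_p\leq\|f\|_2^{2(p-1)/p}\leq e^{2(p-1)h}.
\]
This proves the lemma. \qed

\end{document}
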